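\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sT}{\mathsf T}
\newcommand{\osc}{\operatorname{osc}}

\title[Gaps and oscillations]{Gaps and oscillations in the spectrum\\ of Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The heat trace on a generalized Sierpi\'nski carpet is asymptotic to a power of time multiplied by a log-periodic function. This paper exhibits carpets for which that function is not constant, so that the Weyl ratio has no limit. In the plane this happens for every carpet pattern, once the pattern is drawn on a fine enough grid. In every dimension there are moreover carpets whose Dirichlet and Neumann spectra have infinitely many gaps of ratio as large as desired. The standard carpet itself is not covered.
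\end{abstract}
\maketitle

\section{Introduction}

A generalized Sierpi\'nski carpet carries a canonical Laplacian. It was constructed by Barlow and Bass~\cite{BB89,BB99} and by Kusuoka and Zhou~\cite{KZ92}, and shown to be unique in~\cite{BBKT10}. Its Dirichlet and Neumann spectra are discrete, and the number $\cN(x)$ of eigenvalues below $x$ is comparable to $x^{\alpha}$, where $2\alpha$ is the spectral dimension. Hambly~\cite{Ham11} and Kajino~\cite{Kaj10,Kaj14} proved that
\begin{equation}\label{E:trace}
\sum_j e^{-t\lambda_j}=t^{-\alpha}\big(G(-\log t)+o(1)\big)\qquad(t\downarrow0)
\end{equation}
for a periodic function $G$. By Karamata's theorem, $G$ is constant exactly when the \emph{Weyl ratio} $\cN(x)/x^\alpha$ converges.

\medskip

On the Sierpi\'nski gasket the Weyl ratio does not converge~\cite{FS92,KL93}. The spectrum even has \emph{gaps}, in the sense that $\limsup_j\lambda_{j+1}/\lambda_j>1$, and these improve the convergence of Fourier series~\cite{Str05}. Such statements are known for many finitely ramified fractals, where they come from localized eigenfunctions~\cite{BK97} or from spectral decimation~\cite{HSTZ12}. Neither tool is available on carpets, whose cells meet along infinite sets. Numerical experiments point to oscillations and are compatible with gaps~\cite{BHS09,BKS13}. Kajino~\cite{Kaj13} proved that the on-diagonal heat kernel oscillates at almost every point, but this does not decide the behavior of its integral. To our knowledge the following two questions have remained open. Is there a carpet for which $G$ is not constant? Is there a carpet whose spectrum has gaps?

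\medskip

Both answers are positive. Theorem~\ref{T:gaps} gives a sufficient condition for gaps that involves only the finite graph of first level cells, and Corollary~\ref{C:examples} provides carpets that satisfy it in every dimension. Theorem~\ref{T:osc} shows that oscillation is a much more common phenomenon. Start from \emph{any} planar pattern and subdivide each of its squares into $w\times w$ smaller ones. For all large $w$, the carpet generated by the new pattern has no Weyl limit. An example is the carpet obtained by removing the central $w\times w$ block from a $3w\times3w$ grid.

\medskip

Theorem~\ref{T:gaps} has a parallel in Alonso Ruiz's theorem on the minimal gap of the gasket~\cite{AR21}. There, spacings are followed from one generation to the next, a monotonicity argument shows that the bottom of the spectrum is extremal, and what is left is a statement about a finite graph. The monotonicity is due to the convexity of an explicit inverse branch of the decimation map. On a carpet we use inequalities between two consecutive generations (Proposition~\ref{P:bracket} and Lemmas~\ref{L:bottom}, \ref{L:D} and~\ref{L:N}). The difficulty is that the constants in the known estimates depend on the carpet in an uncontrolled way, and the carpet is itself the building block of its own cells. We use the symmetries of the cube to obtain inequalities with universal constants, in which the unknown quantities either cancel or can be absorbed.

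Several ingredients are classical. Dirichlet--Neumann bracketing is used as in~\cite{KL93,Ham11,Kaj10}. Comparing Poincar\'e and resistance constants by reflections and crossings goes back to~\cite{BB89,KZ92}. Heavy inclusions with weak links are a familiar source of gaps in periodic media~\cite{HL00}, and the test functions of Lemma~\ref{L:D} are modeled on the correctors of periodic homogenization~\cite{JKO94}.

\medskip

Section~\ref{S:prel} collects the facts about the Laplacian that are needed later. Gaps are treated in Section~\ref{S:gaps} and oscillations in Section~\ref{S:osc}. Section~\ref{S:end} records a consequence and what remains open.

\section{Preliminaries and useful facts}\label{S:prel}

Let $d\ge2$, $l\ge3$ and $S\subsetneq\{0,\dots,l-1\}^d$. Put $F_i(x)=(x+i)/l$ and $Q_1=\bigcup_{i\in S}F_i([0,1]^d)$. We call $S$ a \emph{pattern} if it satisfies the usual conditions~\cite{BBKT10,Kaj23}:
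\begin{itemize}[leftmargin=1.5em]
\item $Q_1$ is invariant under the isometries of $[0,1]^d$;
\item $Q_1$ is connected and contains the edges of $[0,1]^d$;
\item (non-diagonality) for each box of the grid $l^{-1}\mathbb Z^d$ whose sides have length $1/l$ or $2/l$, its intersection with $Q_1$ has connected or empty interior.
\end{itemize}
The carpet generated by $S$ is the compact set $K=\bigcup_{i\in S}F_i(K)$. It is connected and locally path connected. Its \emph{faces} are its intersections with the $2d$ faces of the cube. We write $M=\#S$ and denote by $\mu$ the normalized Hausdorff measure on $K$. For a function $u$ on $K$, we write $\|u\|$ for its $L^2(\mu)$ norm, $\bar u$ for its mean, and $u_i=u\circ F_i$.

\subsection{Eigenvalues}
We use the following known result; see~\cite{BB99,BBKT10,Hin13} and the formulation in~\cite[Section 2]{Kaj23}. Up to a constant factor, there is a unique non-zero conservative regular Dirichlet form $(\cE,\cF)$ on $L^2(\mu)$ with the three properties below, where $\cD=\cF\cap C(K)$ and $\cE(u)=\cE(u,u)$.
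\begin{enumerate}[label=(E\arabic*)]
\item If $u\in\cD$ and $g$ is an isometry of the cube, then $u\circ g\in\cD$ and $\cE(u\circ g)=\cE(u)$.
\item A continuous function $u$ lies in $\cD$ if and only if $u_i\in\cD$ for all $i\in S$.
\item There is $\tau>0$ such that $\cE(u)=\frac{\tau}{M}\sum_{i\in S}\cE(u_i)$ for all $u\in\cD$.
\end{enumerate}
Note that also $\|u\|^2=\frac1M\sum_i\|u_i\|^2$. Set $\alpha=\log M/\log\tau$. The heat kernel is continuous, positive, and bounded by $Ct^{-\alpha}$ for $0<t\le1$. In particular the spectrum is discrete and only constants have zero energy. As for any Dirichlet form, truncation does not increase the energy, and
\begin{equation}\label{E:markov}
\cE(u\wedge v)\le\cE(u)+\cE(v),\qquad
\cE(uv)^{1/2}\le\|u\|_\infty\cE(v)^{1/2}+\|v\|_\infty\cE(u)^{1/2}.
\end{equation}

The Neumann eigenvalues $0=\lambda_1^N<\lambda_2^N\le\cdots$ are given by the min-max principle on $\cD$. The Dirichlet eigenvalues $\lambda_1^D\le\lambda_2^D\le\cdots$ are given by the min-max principle on the space $\cD_0$ of functions in $\cD$ that vanish on all faces. For $b\in\{D,N\}$ let $\cN^b(x)=\#\{j:\lambda_j^b<x\}$, and define
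\[
\osc(K)=\min_{b\in\{D,N\}}\frac{\limsup_{x\to\infty}x^{-\alpha}\cN^b(x)}{\liminf_{x\to\infty}x^{-\alpha}\cN^b(x)}.
\]
If $\osc(K)>1$, then neither Weyl ratio converges and the function $G$ in~\eqref{E:trace} is not constant.

\subsection{From one generation to the next}
We include the short proof of the bracketing inequalities.

\begin{proposition}\label{P:bracket}
For every $x>0$,
\begin{equation}\label{E:bracket}
M\cN^D(x)\le\cN^D(\tau x)\le\cN^N(\tau x)\le M\cN^N(x).
\end{equation}
Moreover $\lambda_1^D>0$, and for all $x,y>0$,
\begin{equation}\label{E:osc}
\osc(K)\ge\frac{\cN^D(x)}{\cN^N(y)}\Big(\frac yx\Big)^{\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
Take a subspace of $\cD_0$ of dimension $\cN^D(x)$ whose non-zero elements satisfy $\cE(v)<x\|v\|^2$. Choosing each $u_i$ freely in it defines a function $u\in\cD_0$, by (E2). With (E3) this gives the first inequality. The second holds because $\cD_0\subset\cD$. For the third, require each $u_i$ to be orthogonal to the first $\cN^N(x)$ Neumann eigenfunctions; then $\cE(u)\ge\tau x\|u\|^2$.

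If $\lambda_1^D$ were zero, \eqref{E:bracket} would give $\lambda_M^N=0$, which is false. Finally, iterating~\eqref{E:bracket} shows that both Weyl ratios at $\tau^nx$ lie between $x^{-\alpha}\cN^D(x)$ and $x^{-\alpha}\cN^N(x)$ for all $n\ge0$. Their upper and lower limits are therefore finite and positive, and~\eqref{E:osc} follows.
\end{proof}

\subsection{The graph of cells}
Join $i,j\in S$ by an edge if $|i-j|=1$. This graph is connected. For $f\colon S\to\mathbb R$ let $\cG(f)$ be the sum of $(f(i)-f(j))^2$ over all edges, and for $P\subset S$ let $f_P$ be the mean of $f$ on $P$. Two numbers that can be computed from the pattern will be used:
\begin{equation}\label{E:nurho}
\nu=\min_{f\text{ non-constant}}\frac{\cG(f)}{\sum_{i\in S}(f(i)-f_S)^2},\qquad
\rho=\sum_{k=0}^{l-1}\frac1{a_k},
\end{equation}
where $a_k=\#\{i\in S:i_1=k\}$. By the Cauchy--Schwarz inequality, $M\rho\ge l^2$.

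A \emph{box} in $S$ is a subset that is a product of integer intervals. A \emph{slice} of a box is obtained by fixing one coordinate.

\begin{lemma}\label{L:box}
Let $P\subset S$ be a box whose sides have at most $m$ elements, let $P'$ be a slice of $P$, and let $\cG_P$ be the part of $\cG$ that comes from edges in $P$. Then
\[
\sum_{i\in P}(f(i)-f_P)^2\le\frac{m^2}{4}\,\cG_P(f),\qquad
\#P\,(f_P-f_{P'})^2\le m^2\,\cG_P(f).
\]
\end{lemma}

\begin{proof}
The Laplacian of a path with $k$ vertices has eigenvalues $4\sin^2(p\pi/2k)$, $0\le p<k$, and $4\sin^2(\pi/2k)\ge4/k^2$. The first inequality follows by taking products. On each line of $P$ perpendicular to $P'$, the squared difference between the mean of $f$ and any of its values is at most $m$ times the energy of that line. Averaging over the lines gives $(f_P-f_{P'})^2\le m\,\cG_P(f)/\#P'$, and $\#P\le m\,\#P'$.
\end{proof}

\section{Large gaps}\label{S:gaps}

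\subsection{Gaps in every generation}
The first result says that a spacing at the bottom of the spectrum is reproduced in every generation, and that the graph of cells can force such a spacing.

\begin{theorem}\label{T:gaps}
Let $K$ be a generalized Sierpi\'nski carpet in $\mathbb R^d$ and suppose that
\[
\gamma:=\frac{(M\rho-1)\,\nu}{8d^2}>4.
\]
Then $\lambda_2^N\ge(\sqrt\gamma-1)^2\lambda_1^D$, and for every $n\ge0$ and $b\in\{D,N\}$,
\begin{equation}\label{E:gaps}
\lambda^b_{M^n}\le\tau^n\lambda_1^D<\tau^n\lambda_2^N\le\lambda^b_{M^n+1}.
\end{equation}
In particular both spectra have gaps of ratio at least $(\sqrt\gamma-1)^2$, and $\osc(K)>1$.
\end{theorem}

\begin{proof}
Lemma~\ref{L:tau} gives $\tau\ge M\rho$, so Lemma~\ref{L:bottom} yields $\lambda_2^N/\lambda_1^D\ge(\sqrt\gamma-1)^2>1$. For $\lambda_1^D<x\le\lambda_2^N$ we thus have $\cN^D(x)=\cN^N(x)=1$. By~\eqref{E:bracket}, $\cN^D(\tau^nx)=\cN^N(\tau^nx)=M^n$ for all such $x$, which is~\eqref{E:gaps}. The last claim follows from~\eqref{E:osc}.
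\end{proof}

To obtain examples, let $n\ge1$ and $l=4n+3$, and set
\[
I=\{0,\,2n+1,\,4n+2\},\qquad J=\{n+1,\dots,3n+1\},
\]
\begin{equation}\label{E:core}
S=J^d\cup\{i:\ i_k\in I\text{ for some }k\}.
\end{equation}
Thus $S$ consists of a solid \emph{core} $J^d$ and $3d$ thin \emph{walls} $\{i_k=a\}$, $a\in I$; see Figure~\ref{F:patterns}.

\begin{corollary}\label{C:examples}
For every $d\ge2$ there is $c_d>0$ such that, for all large $l$, the carpet generated by~\eqref{E:core} satisfies
\[
\lambda^b_{M^m+1}\ge c_d\,l\,\lambda^b_{M^m}\qquad\text{for all }m\ge1,\ b\in\{D,N\}.
\]
For $d=2$, gaps are present whenever $l>25000$.
\end{corollary}

\begin{proof}
By Lemma~\ref{L:core}, $\gamma$ is bounded below by a constant multiple of $l$ for large $l$, and $\gamma\ge(l-5)/6144$ if $d=2$. Apply Theorem~\ref{T:gaps}.
\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.27]
\fill[gray!45] (3,3) rectangle (8,8);
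\foreach \a in {0,5,10}{
\fill[gray!45] (\a,0) rectangle (\a+1,11);
\fill[gray!45] (0,\a) rectangle (11,\a+1);}
\draw[very thin] (0,0) grid (11,11);
\end{tikzpicture}
\hspace{4em}
\begin{tikzpicture}[scale=0.33]
\fill[gray!45] (0,0) rectangle (9,9);
\fill[white] (3,3) rectangle (6,6);
\draw[very thin] (0,0) grid (9,9);
\end{tikzpicture}
\caption{The pattern~\eqref{E:core} for $d=2$ and $l=11$, and the refinement with $w=3$ of the standard pattern.}
\label{F:patterns}
\end{figure}

\subsection{Key properties of the energy}
Throughout this subsection $K$ is an arbitrary carpet and
\[
\beta=(\lambda_1^D)^{-1/2}+(\lambda_2^N)^{-1/2}.
\]

\begin{lemma}\label{L:face}
If $v\in\cD$ vanishes on one face, then $\bar v^2\le2d\,\beta^2\cE(v)$.
\end{lemma}

\begin{proof}
We may assume $\bar v=1$. Composing $v$ with isometries gives functions $v^1,\dots,v^{2d}$, all with the mean and the energy of $v$, such that $v^k$ vanishes on the $k$-th face. The function $z=(\min_kv^k)_+$ lies in $\cD_0$, and $\cE(z)\le2d\,\cE(v)$ by~\eqref{E:markov}. Pointwise, $1\le z+\max_k|1-v^k|$. Hence
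\[
1\le\|z\|+\Big(\sum_k\|1-v^k\|^2\Big)^{1/2}
\le\Big(\frac{2d\,\cE(v)}{\lambda_1^D}\Big)^{1/2}+\Big(\frac{2d\,\cE(v)}{\lambda_2^N}\Big)^{1/2}.\qedhere
\]
\end{proof}

Define
\begin{align*}
\cC&=\inf\{\cE(u):u\in\cD,\ u=0\text{ on }\{x_1=0\},\ u=1\text{ on }\{x_1=1\}\},\\
\kappa&=\inf\{\cE(v):v\in\cD,\ v=0\text{ on }\{x_1=0\},\ \|v\|=1\}.
\end{align*}
Both are finite by regularity. Lemma~\ref{L:face}, applied to $u$ and $1-u$, shows that $\cC>0$. Together with $\|v-\bar v\|^2\le\cE(v)/\lambda_2^N$ it also shows that $\kappa>0$.

The next lemma is the shorting bound of Barlow and Bass~\cite{BB99}.

\begin{lemma}\label{L:tau}
$\tau\ge M\rho$.
\end{lemma}

\begin{proof}
Let $v$ be admissible for $\cC$. Averaging does not increase the energy, so we may assume that $v$ is invariant under the reflections $x_k\mapsto1-x_k$, $k\ge2$. Put $s_k=\rho^{-1}\sum_{j<k}a_j^{-1}$ and $u_i=s_{i_1}+(s_{i_1+1}-s_{i_1})v$. These pieces agree where cells meet, so they define a function $u$ that is admissible for $\cC$. Therefore
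\[
\cC\le\frac\tau M\sum_ka_k(s_{k+1}-s_k)^2\cE(v)=\frac{\tau}{M\rho}\,\cE(v).
\]
Take the infimum over $v$ and divide by $\cC$.
\end{proof}

We now apply the Poincar\'e inequality of $K$ to each of its cells. The result is an inequality in which $\lambda_2^N$ appears on both sides.

\begin{lemma}\label{L:bottom}
$\displaystyle 1+\big(\lambda_2^N/\lambda_1^D\big)^{1/2}\ge\Big(\frac{(\tau-1)\nu}{8d^2}\Big)^{1/2}$.
\end{lemma}

\begin{proof}
Let $u\in\cD$ and $f(i)=\overline{u_i}$. Suppose that $i,j\in S$ and $j=i+e_k$, and let $g$ be the reflection $x_k\mapsto1-x_k$. Then $u_i-u_j\circ g$ vanishes on the face $\{x_k=1\}$ and has mean $f(i)-f(j)$. By Lemma~\ref{L:face},
\[
(f(i)-f(j))^2\le4d\,\beta^2\big(\cE(u_i)+\cE(u_j)\big).
\]
Each cell has at most $2d$ neighbors, so $\cG(f)\le8d^2\beta^2\sum_i\cE(u_i)$. Consequently
\[
\|u-\bar u\|^2=\frac1M\sum_i\|u_i-f(i)\|^2+\frac1M\sum_i(f(i)-f_S)^2
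\le\Big(\frac1{\lambda_2^N}+\frac{8d^2\beta^2}{\nu}\Big)\frac{\cE(u)}{\tau}.
\]
The best constant in this inequality is $1/\lambda_2^N$. Hence $\tau-1\le8d^2\beta^2\lambda_2^N/\nu$, which is the claim.
\end{proof}

\subsection{The examples at finite level}

\begin{lemma}\label{L:core}
The set~\eqref{E:core} is a pattern. It satisfies $M\rho\ge c\,l^3$ and $\nu\ge c\,l^{-2}$ with $c=c(d)>0$. If $d=2$, then $M\rho-1\ge l^2(l-5)/24$ and $\nu\ge1/(8l^2)$.
\end{lemma}

\begin{proof}
Only non-diagonality needs an argument. Of two consecutive integers in $\{0,\dots,l-1\}$, one belongs to each of the sets $I,J$ that contains the other; call it the preferred one. Changing a coordinate of $i\in S$ to its preferred value keeps $i$ in $S$. So in a box with sides of one or two elements, every element of $S$ is joined within $S$ to the cell whose coordinates are all preferred.

Let $m=\#J=(l-1)/2$. Then $M\ge m^d$, and $a_k\le3(d-1)l^{d-2}$ for the $(l-3)/2$ values $k\notin I\cup J$. This gives $M\rho\ge c\,l^3$. For $d=2$ it gives $M\rho\ge(l-1)^2(l-3)/24\ge1+l^2(l-5)/24$.

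Now let $\cG(f)=1$, and subtract a constant so that $f$ has mean zero on the core. By Lemma~\ref{L:box}, the sum of $(f-f_P)^2$ over $P$ is at most $l^2$ when $P$ is the core or a wall. Let $P_0=\{i_1=2n+1\}$. The set $P'=P_0\cap J^d$ is a slice of the core, so $m^df_{P'}^2\le l^2$. Also
\[
m^{d-1}(f_{P'}-f_{P_0})^2\le\sum_{i\in P_0}(f(i)-f_{P_0})^2\le l^2.
\]
Two non-parallel walls $P_1,P_2$ share a slice, so $l^{d-1}(f_{P_1}-f_{P_2})^2\le4l^2$. Every wall is reached from $P_0$ in at most two such steps. Hence $l^{d-1}f_P^2\le C(d)\,l^2$ for every wall $P$. Summing over the core and the walls gives $\sum_Sf^2\le C'(d)\,l^2$, that is, $\nu\ge c\,l^{-2}$.

If $d=2$, the core contributes at most $m^2/4\le l^2/16$ to $\sum_Sf^2$. There are fewer than $5l$ other cells. Each is within graph distance $3l/2$ of every cell of the core, so that $f^2\le3l/2$ there. Thus $\sum_Sf^2\le8l^2$.
\end{proof}

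\section{Oscillations in the plane}\label{S:osc}

\subsection{Refinements of a pattern}
From now on $d=2$. Fix a pattern $S_0\subsetneq\{0,\dots,l_0-1\}^2$ with $M_0$ elements. Its \emph{refinement} of order $w$ is
\[
S=\{wi+j:\ i\in S_0,\ j\in\{0,\dots,w-1\}^2\},\qquad l=wl_0,\quad M=w^2M_0.
\]
It has the same set $Q_1$ as $S_0$ and is again a pattern. It is a disjoint union of $M_0$ \emph{blocks} of size $w\times w$. Denote its carpet by $K^{(w)}$. The number $\rho$ in~\eqref{E:nurho} does not depend on $w$. Moreover $\rho>1$, because $a_k\le l$ for all $k$ and $a_k<l$ for some $k$. For the standard pattern, $\rho=7/6$.

\begin{theorem}\label{T:osc}
For every planar pattern,
\[
\liminf_{w\to\infty}\osc(K^{(w)})\ge\rho>1.
\]
In particular, for all but finitely many $w$, neither Weyl ratio of $K^{(w)}$ converges and the function $G$ in~\eqref{E:trace} is not constant.
\end{theorem}

\begin{proof}
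For $Y>2\pi^2$ consider the numbers of lattice points
\[
n_-(Y)=\#\{p,q\ge1:\pi^2(p^2+q^2)<Y\},\qquad
n_+(Y)=\#\{p,q\ge0:\pi^2(p^2+q^2)\le Y\}.
\]
Fix $Y$. Since $4k^2\tan^2(p\pi/2k)\to\pi^2p^2$ as $k\to\infty$, Lemma~\ref{L:D} provides an integer $k=k(Y)$ such that, for all $w\ge k$,
\[
\cN^D\big(\tau\cC Y/k^2\big)\ge M_0\lfloor w/k\rfloor^2n_-(Y).
\]
Similarly, $4w^2\sin^2(p\pi/2w)$ is at least $4p^2$ for $0\le p<w$ and tends to $\pi^2p^2$. So Lemma~\ref{L:N} with $y=Y/w^2$ gives, for all large $w$,
\[
\cN^N\Big(\frac{\tau\cC Y}{(w+A\sqrt Y)^2}\Big)\le M_0\,n_+(Y),
\]
where $A$ does not depend on $w$. Insert both bounds in~\eqref{E:osc}. The unknown factor $\tau\cC$ cancels, and
\begin{equation}\label{E:final}
\osc(K^{(w)})\ge\frac{n_-(Y)}{n_+(Y)}\Big\lfloor\frac wk\Big\rfloor^2\Big(\frac{k}{w+A\sqrt Y}\Big)^{2\alpha}.
\end{equation}
By Lemma~\ref{L:tau}, $1-\alpha\ge\log\rho/\log(w^2M_0\rho)$. Therefore $\liminf_{w\to\infty}(w/k)^{2-2\alpha}\ge\rho$, and the lower limit of the right side of~\eqref{E:final} is at least $\rho\,n_-(Y)/n_+(Y)$. Finally $n_-(Y)/n_+(Y)\to1$ as $Y\to\infty$.
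\end{proof}

\subsection{Key properties of the boundary averages}
Write $K=K^{(w)}$, and denote its left, right, bottom and top faces by $\sL,\sR,\sB,\sT$. Since $\tau\ge M\rho>M$, we have $\alpha<1$. The heat kernel bound then shows that the kernel of the $1$-resolvent is bounded. Thus $\|u\|_\infty^2\le C(\cE(u)+\|u\|^2)$ and $\cF=\cD$.

It follows that the infimum $\cC$ is attained by a unique function $\psi$. It satisfies $\cE(v,\psi)=0$ whenever $v$ vanishes on $\sL\cup\sR$. By uniqueness,
\[
0\le\psi\le1,\qquad\psi(x_1,1-x_2)=\psi(x_1,x_2),\qquad\psi(1-x_1,x_2)=1-\psi(x_1,x_2).
\]
Let $\psi'(x_1,x_2)=\psi(x_2,x_1)$. We define an average of $u\in\cF$ over $\sR$ by
\[
\sigma_\sR(u)=\cC^{-1}\cE(u\psi,\psi).
\]
The averages $\sigma_\sL,\sigma_\sT,\sigma_\sB$ are defined by the same formula with $\psi$ replaced by $1-\psi$, $\psi'$ and $1-\psi'$, respectively. To ease the notation we write $\varepsilon(u)=(\cE(u)/\cC)^{1/2}$.

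\begin{lemma}\label{L:sigma}
Let $u\in\cF$ and let $\mathsf F$ be a face.
\begin{enumerate}[label={\rm(\roman*)},leftmargin=2.5em]
\item $\sigma_{\mathsf F}(u)$ depends only on $u|_{\mathsf F}$. It is non-negative if $u\ge0$, and $\sigma_{\mathsf F}(1)=1$.
\item If $u$ vanishes on the face opposite to $\mathsf F$, then $|\sigma_{\mathsf F}(u)|\le\varepsilon(u)$.
\item $(\sigma_\sR(u)-\sigma_\sL(u))^2+(\sigma_\sT(u)-\sigma_\sB(u))^2\le\varepsilon(u)^2$.
\item If $i,i+e_1\in S$, then $\sigma_\sR(u_i)=\sigma_\sL(u_{i+e_1})$. If $i,i+e_2\in S$, then $\sigma_\sT(u_i)=\sigma_\sB(u_{i+e_2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry let $\mathsf F=\sR$. The function $u\psi$ equals $u$ on $\sR$ and vanishes on $\sL$, so $\sigma_\sR(u)$ depends only on $u|_\sR$. If $u\ge0$ and $t>0$, then $(\psi+tu\psi)\wedge1$ is admissible for $\cC$. Hence $\cE(\psi+tu\psi)\ge\cE(\psi)$, and letting $t\downarrow0$ gives $\sigma_\sR(u)\ge0$. This proves (i).

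The definitions give $\sigma_\sR(u)-\sigma_\sL(u)=\cC^{-1}\cE(u,\psi)$ and $\sigma_\sT(u)-\sigma_\sB(u)=\cC^{-1}\cE(u,\psi')$. Under $x_1\mapsto1-x_1$ the function $\psi-\frac12$ is odd and $\psi'$ is even, so $\cE(\psi,\psi')=0$. Now (iii) is Bessel's inequality, and (ii) follows from (i) and (iii).

For (iv), let $g$ be the reflection $x_1\mapsto1-x_1$. Then $\sigma_\sL(u_{i+e_1})=\sigma_\sR(u_{i+e_1}\circ g)$, and $u_{i+e_1}\circ g=u_i$ on $\sR$. The vertical case is the same.
\end{proof}

The next lemma is where the topology of the plane is used.

\begin{lemma}\label{L:cross}
For every $u\in\cF$ and all faces $\mathsf F,\mathsf F'$,
\[
|\sigma_{\mathsf F}(u)-\sigma_{\mathsf F'}(u)|\le2\varepsilon(u),\qquad
\|u-\sigma_{\mathsf F}(u)\|^2\le\Big(\frac4\kappa+\frac{18}{\cC}\Big)\cE(u).
\]
\end{lemma}

\begin{proof}
Write $\varepsilon=\varepsilon(u)$. Let $t$ be the supremum of those $s$ for which some component of $\{u>s\}$ meets both $\sL$ and $\sR$.

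Let $t<s'<s$, and let $U$ be the union of the components of $\{u>s'\}$ that meet $\sL$. Then $U$ misses $\sR$. Split $v=(u-s)_+$ as $v'+v''$, where $v'=v\mathbf 1_U$. The sets $\{u\ge s\}\cap U$ and $\{u\ge s\}\setminus U$ are compact and disjoint, so a cell of sufficiently high level meets at most one of them. Iterating (E2) and (E3), we find that $v',v''\in\cF$ and $\cE(v')+\cE(v'')=\cE(v)\le\cE(u)$. Since $v'$ vanishes on $\sR$ and $v''$ vanishes on $\sL$, the definition of $\kappa$ and Lemma~\ref{L:sigma} give
\[
\|v\|^2\le\cE(u)/\kappa,\qquad\sigma_\sL(v)=\sigma_\sL(v')\le\varepsilon,\qquad\sigma_\sR(v)=\sigma_\sR(v'')\le\varepsilon.
\]
We have $u\le s+v$. Letting $s\downarrow t$,
\begin{equation}\label{E:above}
\|(u-t)_+\|^2\le\cE(u)/\kappa,\qquad\sigma_\sL(u),\ \sigma_\sR(u)\le t+\varepsilon.
\end{equation}

If $s'<t$, then $\{u>s'\}$ contains a path from $\sL$ to $\sR$. Every path from $\sB$ to $\sT$ meets it. Hence no component of $\{u<s'\}$ meets both $\sB$ and $\sT$, and the same argument applied to $(s-u)_+$, $s<s'$, gives
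\begin{equation}\label{E:below}
\|(t-u)_+\|^2\le\cE(u)/\kappa,\qquad\sigma_\sB(u),\ \sigma_\sT(u)\ge t-\varepsilon.
\end{equation}

By~\eqref{E:above} and~\eqref{E:below}, the average over a vertical face exceeds the average over a horizontal face by at most $2\varepsilon$. Applying this to $-u$ gives the reverse bound. Opposite faces are covered by Lemma~\ref{L:sigma}(iii), so the first claim holds. It follows that $|\sigma_{\mathsf F}(u)-t|\le3\varepsilon$ for each face. Since $\|u-t\|^2\le2\cE(u)/\kappa$, the second claim follows.
\end{proof}

It remains to eliminate $\kappa$. As in Lemma~\ref{L:bottom}, this is done by applying the last inequality to the cells.

\begin{lemma}\label{L:uniform}
There is a constant $A_0$, depending only on $S_0$, such that for all $w\ge2$, all $u\in\cF$ and every face $\mathsf F$,
\[
\|u-\sigma_{\mathsf F}(u)\|\le A_0\,\varepsilon(u).
\]
\end{lemma}

\begin{proof}
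First let $f\colon S\to\mathbb R$ vanish on the column $\{i_1=0\}$. By Lemma~\ref{L:box}, the mean of $f$ on a block differs from its mean on any slice of that block by at most $\cG(f)^{1/2}$. The means on two facing slices of adjacent blocks also differ by at most $\cG(f)^{1/2}$. Following a chain of blocks from the left side, we get $|f_P|\le3M_0\cG(f)^{1/2}$ for every block $P$. With Lemma~\ref{L:box} again,
\begin{equation}\label{E:graphP}
\sum_{i\in S}f(i)^2\le\Big(\frac14+9M_0^3\Big)w^2\cG(f)\le10M_0^3w^2\cG(f).
\end{equation}

Now let $v\in\cF$ vanish on $\sL$, and put $f(i)=\sigma_\sL(v_i)$. Then $f$ vanishes on $\{i_1=0\}$. Adjacent cells $i,j$ have the same average on their common face, by Lemma~\ref{L:sigma}(iv). So Lemma~\ref{L:cross} gives $|f(i)-f(j)|\le2\varepsilon(v_i)+2\varepsilon(v_j)$, and hence $\cG(f)\le32\,\cC^{-1}\sum_i\cE(v_i)$. Using Lemma~\ref{L:cross}, \eqref{E:graphP} and (E3),
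\[
\|v\|^2\le\frac2M\sum_i\big(\|v_i-f(i)\|^2+f(i)^2\big)
\le\frac2\tau\Big(\frac4\kappa+\frac{18+320M_0^3w^2}{\cC}\Big)\cE(v).
\]
The best constant in this inequality is $1/\kappa$, which is finite. Since $\tau\ge l^2\ge9w^2\ge36$, we obtain
\[
\frac1\kappa\le\frac{2}{9\kappa}+\frac{1+72M_0^3}{\cC}.
\]
Thus $\cC/\kappa$ is bounded in terms of $M_0$, and Lemma~\ref{L:cross} completes the proof.
\end{proof}

\subsection{Counting eigenvalues at finite level}
The next two lemmas bound the eigenvalues of $K$ by explicit functions of the frequencies of a square grid. To first order at low frequency, both bounds equal $\tau\cC$ times the corresponding eigenvalue of the grid. This plays the role of the linearization of the inverse branch at zero in spectral decimation.

\subsubsection{Dirichlet spectrum}

\begin{lemma}\label{L:D}
Let $2\le k\le w$ and $t_p=4\tan^2(p\pi/2k)$. For every $y>0$,
\[
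\cN^D(\tau\cC y)\ge M_0\lfloor w/k\rfloor^2\,\#\{1\le p,q<k:\ t_p+t_q+t_pt_q<y\}.
\]
\end{lemma}

\begin{proof}
The pattern $S$ contains $M_0\lfloor w/k\rfloor^2$ disjoint boxes of size $k\times k$. Fix one of them. Label the corners of its cells by $\{0,\dots,k\}^2$, and let $f$ be a function on these corners that vanishes on the boundary of the box. For a cell $i$ of the box with corner values $f_{00},f_{10},f_{01},f_{11}$, put
\[
u_i=f_{00}(1-\psi)(1-\psi')+f_{10}\,\psi(1-\psi')+f_{01}(1-\psi)\psi'+f_{11}\,\psi\psi'.
\]
Put $u_i=0$ for all other cells. By the boundary values and the symmetries of $\psi$ and $\psi'$, the pieces agree where cells meet. So they define $u\in\cD_0$.

With $\chi=\psi-\frac12$ and $\chi'=\psi'-\frac12$, write $u_i=a+b\chi+c\chi'+e\chi\chi'$. The four terms have different parities under the two coordinate reflections. They are therefore orthogonal both in $L^2(\mu)$ and for $\cE$. By~\eqref{E:markov}, $\cE(\chi\chi')\le\cC$. Hence
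\begin{equation}\label{E:cell}
\|u_i\|^2\ge a^2,\qquad\cE(u_i)\le\cC(b^2+c^2+e^2).
\end{equation}

The coefficients $a,b,c,e$ are obtained from the corner values by taking, in each of the two directions, either the mean or the difference. The mean and the difference of $\sin(p\pi m/k)$ at $m$ and $m+1$ are
\[
\cos\frac{p\pi}{2k}\,\sin\frac{p\pi(m+\frac12)}{k}
\qquad\text{and}\qquad
2\sin\frac{p\pi}{2k}\,\cos\frac{p\pi(m+\frac12)}{k}.
\]
As functions of $0\le m<k$, these sines with $1\le p<k$ are orthogonal and have squared norm $k/2$, and the same holds for the cosines. So the quadratic forms $\sum a^2$ and $\sum(b^2+c^2+e^2)$, summed over the cells of the box, are both diagonal in the basis $f(m,n)=\sin(p\pi m/k)\sin(q\pi n/k)$. The ratio of the second to the first on this basis element is $t_p+t_q+t_pt_q$.

Take the span of the basis elements for which this ratio is less than $y$, in all the boxes. By~\eqref{E:cell} and (E3), $\cE(u)<\tau\cC y\|u\|^2$ for every non-zero element of it.
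\end{proof}

\subsubsection{Neumann spectrum}

\begin{lemma}\label{L:N}
Let $w\ge2$, $s_p=4\sin^2(p\pi/2w)$ and $A=A_0+2$. For every $y>0$,
\[
\cN^N\Big(\frac{\tau\cC y}{(1+A\sqrt y)^2}\Big)\le M_0\,\#\{0\le p,q<w:\ s_p+s_q<y\}.
\]
\end{lemma}

\begin{proof}
Let $u\in\cF$ and fix a block $P$. Put $E=\sum_{i\in P}\varepsilon(u_i)^2$, and define on $P$
\[
g(i)=\sigma_\sL(u_i),\qquad h(i)=\sigma_\sB(u_i).
\]
Let $\hat g_{pq},\hat h_{pq}$ be their coefficients in the orthonormal product basis of eigenvectors of the path with $w$ vertices, and let $|\cdot|$ be the norm of $\ell^2(P)$.

By Lemma~\ref{L:sigma}(iv), the horizontal differences of $g$ are the numbers $\sigma_\sR(u_i)-\sigma_\sL(u_i)$. The vertical differences of $h$ are the numbers $\sigma_\sT(u_i)-\sigma_\sB(u_i)$. So Lemma~\ref{L:sigma}(iii) gives
\[
\sum_{p,q}\big(s_p\hat g_{pq}^2+s_q\hat h_{pq}^2\big)\le E.
\]
Define a function $z$ on $P$ by $\hat z_{00}=\hat g_{00}$ and, for $(p,q)\ne(0,0)$,
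\[
\hat z_{pq}=\frac{s_p\hat g_{pq}+s_q\hat h_{pq}}{s_p+s_q}.
\]
By convexity, $\sum_{p,q}(s_p+s_q)\hat z_{pq}^2\le E$. Each $\hat z_{pq}$ lies between $\hat g_{pq}$ and $\hat h_{pq}$, so Lemma~\ref{L:cross} yields $|z-g|\le|h-g|\le2\sqrt E$.

Impose on $u$ the linear conditions $\hat z_{pq}=0$ for all $(p,q)$ with $s_p+s_q<y$. Then $|z|^2\le E/y$, and by Lemma~\ref{L:uniform},
\[
\Big(\sum_{i\in P}\|u_i\|^2\Big)^{1/2}
\le\Big(\sum_{i\in P}\|u_i-g(i)\|^2\Big)^{1/2}+|g-z|+|z|
\le\big(A_0+2+y^{-1/2}\big)\sqrt E.
\]
If these conditions hold in all $M_0$ blocks, then summing and using (E3) gives
\[
\cE(u)\ge\tau\cC y\,(1+A\sqrt y)^{-2}\|u\|^2.
\]
The min-max principle finishes the proof.
\end{proof}

\section{Conclusion and final remarks}\label{S:end}

Gaps and a non-convergent Weyl ratio both occur on generalized Sierpi\'nski carpets, although these sets are infinitely ramified. The results also provide non-real complex dimensions. By~\cite{Kaj14}, the error $o(1)$ in~\eqref{E:trace} is bounded by a positive power of $t$. Taking the Mellin transform, each non-zero Fourier coefficient of $G$ produces a pole of the spectral zeta function $\sum_{\lambda_j>0}\lambda_j^{-s}$; compare~\cite{ST13}. Hence, for every carpet covered by Theorem~\ref{T:gaps} and for $K^{(w)}$ with $w$ large, this function has a pole at $\alpha+2\pi ik/\log\tau$ for some integer $k\ne0$.

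Our arguments need a large grid. They do not decide whether $G$ is constant, or whether gaps exist, for the standard carpet or the Menger sponge. By~\eqref{E:osc}, the first question would be settled by one rigorous lower bound for $\cN^D$ and one rigorous upper bound for $\cN^N$, provided they are sharp enough. An extension of Theorem~\ref{T:osc} to higher dimensions would require a substitute for the crossing argument in Lemma~\ref{L:cross}.

\end{document}
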